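\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\M{\mathbb M}
\def\J{\mathbb J}\def\D{\mathbb D}\def\HH{\mathbb H}
\def\L{\mathcal L}\def\N{\mathcal N}\def\cE{\mathcal E}\def\P{\mathbf P}
\def\eps{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Knudsen layers over rough walls]{Boltzmann boundary layers over rough Maxwell walls and the effective slip law in fluid limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady hard sphere Boltzmann equation above a bounded Lipschitz graph. The wall obeys Maxwell's reflection law, with a measurable accommodation coefficient bounded away from zero. Both the graph and the coefficient may vary on the scale of the mean free path. With no further structure, we solve the linear three-dimensional Knudsen layer problem for data that do not decay along the wall, and we classify the solutions of subquadratic growth. Over a stationary ergodic wall the layer tends to a deterministic state. For independent cells the rate is the inverse distance to the wall, and this is sharp. The limit defines a positive $3\times3$ slip matrix which satisfies the Onsager--Casimir relations. We then show that, at any bounded Reynolds number, every solution of the nonlinear equation has this layer structure at the wall. As an application we derive the Navier--Stokes--Fourier system and its first-order slip boundary condition for small flows over a random wall.
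\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Problem setting}
Lengths are measured in mean free paths. The gas fills $\Omega=\{x=(x',x_3):x_3>h(x')\}$, and its density $F(x,v)$ satisfies
\[
v\cdot\nabla F=Q(F,F),\qquad
Q(F_1,F_2)=\int_{\R^3\times\mathbb S^2}|(v-v_*)\cdot\omega|\,[F_1(v_*')F_2(v')-F_1(v_*)F_2(v)]\,dv_*d\omega,
\]
where $v',v_*'$ are the post-collisional velocities. The wall is at rest at unit temperature, and it has a measurable accommodation coefficient $\alpha$. Our standing assumption is that, for some $M\ge1$,
\begin{equation}\label{wall}
-M\le h\le0,\qquad |\nabla h|\le M,\qquad M^{-1}\le\alpha\le1 .
\end{equation}
Thus $\Omega$ contains $\R^3_+=\{x_3>0\}$. We refer to $\{x_3=0\}$ as \emph{the plane}.

Let $m=(2\pi)^{-3/2}e^{-|v|^2/2}$, $F=m(1+f)$ and $\la f,g\ra=\int fg\,m\,dv$. Put
\[
\Gamma(f,g)=\tfrac1{2m}\big(Q(mf,mg)+Q(mg,mf)\big),\qquad \L f=-2\Gamma(1,f)=\nu f-Kf,
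\]
where the collision frequency $\nu$ is comparable to $1+|v|$. With $n$ the outer normal, Maxwell's reflection operator is
\[
\mathcal Bf=(1-\alpha)f(x,v-2(v\cdot n)n)+\alpha P_\gamma f,\qquad
P_\gamma f=\sqrt{2\pi}\int_{v\cdot n>0}f\,m\,(v\cdot n)\,dv .
\]
The linear layer problem is
\begin{equation}\label{lin}
\begin{cases}
v\cdot\nabla f+\L f=g,& x\in\Omega,\\
f=\mathcal Bf+r,& x\in\partial\Omega,\ v\cdot n<0 .
\end{cases}
\end{equation}
The nonlinear problem is the case $g=\Gamma(f,f)$, $r=0$.

The null space $\N$ of $\L$ is spanned by $1$ and the four components of $\chi=(v,\frac{|v|^2-5}2)$. We write the orthogonal projection on $\N$ as
\[
\P f=p+U\cdot\chi,\qquad U=(u,\theta)\in\R^4,\qquad f^\perp=f-\P f .
\]
Here $p,u,\theta$ are the fluctuations of pressure, momentum and temperature. Let $\J$ be the $4\times3$ matrix $\J_{ik}=(\chi_iv_k)^\perp$, and let $\hat\J=\L^{-1}\J$. The viscosity and the heat conductivity are $\kappa_1=\la\J_{13},\hat\J_{13}\ra$ and $\kappa_2=\la\J_{43},\hat\J_{43}\ra$. We set
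\[
\kappa=\mathrm{diag}(\kappa_1,\kappa_1,\kappa_1,\kappa_2),\qquad \HH=\{\xi\in\R^4:\xi_3=0\}.
\]
For $\xi\in\HH$ put $J_\xi=v_3\,\xi\cdot\chi\in\N^\perp$ and $\hat J_\xi=\L^{-1}J_\xi$. By isotropy and parity,
\begin{equation}\label{JJ}
\la J_\xi,\hat J_\zeta\ra=\xi\cdot\kappa\zeta,\qquad \la v_3\hat J_\xi,\hat J_\zeta\ra=0\qquad(\xi,\zeta\in\HH).
\end{equation}

Let $\|f\|_\nu^2=\la\nu f,f\ra$ and $\|g\|_{1/\nu}^2=\la\nu^{-1}g,g\ra$. At a wall point let $(f,g)_\pm=\int_{\pm v\cdot n>0}fg\,|v\cdot n|\,m\,dv$, with norms $|\cdot|_\pm$. For $O\subset\R^3$ define
\[
\|f\|_O^2=\int_{O\cap\Omega}\|f\|_\nu^2,\qquad
G(O)=\int_{O\cap\Omega}\|g\|_{1/\nu}^2+\int_{O\cap\partial\Omega}|r|_-^2 .
\]
The local size of $f$ at $x\in\overline{\R^3_+}$ is $[f](x)=\|f\|_{B_\ell(x)}$, where $\ell=8M$. A \emph{solution} is a distributional solution such that $\|f\|_\nu$ is locally square integrable up to the wall, and its traces along characteristics have $|f|_\pm\in L^2_{\rm loc}(\partial\Omega)$. The data are \emph{compatible} if $g\in\N^\perp$ and $(r,1)_-=0$ at almost every point. Finally, $\la x\ra=(1+|x|^2)^{1/2}$.

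\subsection{Main results}
\subsubsection{Linear problem}
The first theorem holds for every wall satisfying \eqref{wall}.

\begin{theorem}\label{T1}
{\rm(i)} Let the data be compatible, with
\begin{equation}\label{data}
G(B_\ell(y))^{1/2}\le\la y_3\ra^{-3}\qquad(y\in\overline{\R^3_+}).
\end{equation}
Then \eqref{lin} has exactly one solution such that $[f]$ is bounded and $[p](x)\to0$ as $x_3\to\infty$. It satisfies $[f]\le C$ and $[f^\perp](x)\le C\la x_3\ra^{-1}$, with $C=C(M)$.

{\rm(ii)} For $\xi\in\HH$ let $\Psi_\xi$ be the solution with $g=J_\xi\mathbf 1_{x_3<0}$ and $r=\hat J_\xi-\mathcal B\hat J_\xi$. Then
\begin{equation}\label{Phi}
\Phi_\xi=(x_3)_+\,\xi\cdot\chi-\hat J_\xi+\Psi_\xi
\end{equation}
solves \eqref{lin} with zero data. Conversely, let $f$ be a solution with zero data and $[f]=O(\la x\ra^s)$ for some $s<2$. Then $f=c+\Phi_\xi$ with $c\in\R$ and $\xi\in\HH$.
\end{theorem}

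Now let $(h,\alpha,g,r)$ be random, with \eqref{wall} and \eqref{data} valid for every realization. We call it \emph{ergodic} if its law is stationary and ergodic under horizontal translations by $\Z^2$. Periodic walls are an example. We say that it has \emph{independent cells} if it is a translation covariant function of i.i.d.\ variables $(\omega_j)_{j\in\Z^2}$, and its values above $x'$ depend only on the $\omega_j$ with $|j-x'|\le M$.

\begin{theorem}\label{T2}
Let $(h,\alpha,g,r)$ be ergodic, and let $f$ be given by Theorem \ref{T1}{\rm(i)}.

{\rm(i)} There is a deterministic $U^\infty\in\HH$ such that, almost surely, $[f-U^\infty\cdot\chi](x)\to0$ as $x\to\infty$ in any cone $x_3\ge c|x|$.

{\rm(ii)} If the cells are independent, then
\[
\mathbb P\big([f-U^\infty\cdot\chi](x)>Ct/x_3\big)\le e^{-t^2}\qquad(t\ge1,\ x_3\ge1).
\]
The rate $1/x_3$ cannot be improved.

{\rm(iii)} Define the \emph{slip matrix} $\Lambda:\HH\to\HH$ by letting $\Lambda\xi$ be the value of $U^\infty$ for $f=\Psi_\xi$. Then $\xi\cdot\kappa\Lambda\xi>0$ for $\xi\ne0$, and
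\begin{equation}\label{onsager}
\Lambda_{12}=\Lambda_{21},\qquad \kappa_1\Lambda_{i4}=-\kappa_2\Lambda_{4i}\quad(i=1,2).
\end{equation}
\end{theorem}

\subsubsection{Nonlinear problem}
In a ball of radius $R$ the Knudsen number is $1/R$. Hence the constant $C_0$ below is a Reynolds number. It need not be small.

\begin{theorem}\label{T3}
Let $C_0>0$ and $0<\mu<1$. Let $B_R$, $R\ge1$, be centered on the plane. Suppose that $f$ solves \eqref{lin} in $B_R$ with $g=\Gamma(f,f)$ and $r=0$, and that $\|f(x)\|_\nu\le C_0/R$ there. Then there are $c\in\R$ and $\xi\in\HH$, with $|\xi|\le CR^{-2}$, such that
\begin{equation}\label{law}
\rho^{-3/2}\|f-c-\Phi_\xi\|_{B_\rho}\le C\,R^{-2-\mu}\rho^{1+\mu}\qquad(1\le\rho\le R).
\end{equation}
The constant $C$ depends only on $M$, $C_0$ and $\mu$.
\end{theorem}

The slip $\Lambda\xi$ is of order $R^{-2}$, and the error in \eqref{law} is smaller as long as $\rho\ll R^{\mu/(1+\mu)}$. So the Knudsen layer ansatz holds for every such solution, however it is driven.

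For the fluid limit we drive the gas by a source. Let $S\in C_c^\infty(\R^3_+\times\R^3)$ with $S(X,\cdot)\in\N^\perp$, and consider \eqref{lin} with
\begin{equation}\label{forced}
g=\Gamma(f,f)+\eps^2S(\eps x,v),\qquad r=0 .
\end{equation}
Put $f^\eps(X,v)=\eps^{-1}f(X/\eps,v)$ and $\P f^\eps=p^\eps+U^\eps\cdot\chi$. Let $\mathcal Q$ be the symmetric bilinear map with $\mathcal Q(U,U)=(u\otimes u-\frac13|u|^2I,\frac52\theta u)$. We write $\dv U=\dv u$, and we regard a pressure gradient as a vector in $\R^4$ with last entry zero.

\begin{theorem}\label{T4}
There is $\delta_0>0$ with the following properties.

{\rm(i)} Let the wall be ergodic. Almost surely, every family of solutions of \eqref{lin}, \eqref{forced} with $\|f^\eps(X)\|_\nu\le\delta_0\la X\ra^{-2}$ satisfies
\[
\eps^{-1}(U^\eps-U^0)\rightharpoonup U^1\quad\text{in }L^2(\R^3_+)\qquad(\eps\to0).
\]
The limits are deterministic. The first solves the Navier--Stokes--Fourier system
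\begin{equation}\label{NSF}
\dv\mathcal Q(U^0,U^0)-\kappa\Delta U^0+\nabla\pi^0=-\dv\la\hat\J,S\ra,\qquad \dv U^0=0,\qquad U^0|_{X_3=0}=0 .
\end{equation}
Let $f^0=U^0\cdot\chi$ and $\psi=\L^{-1}(\Gamma(f^0,f^0)+S-v\cdot\nabla f^0)$. The second limit solves, in the sense of \eqref{vw},
\begin{equation}\label{first}
\begin{cases}
2\dv\mathcal Q(U^0,U^1)-\kappa\Delta U^1+\nabla\pi^1=\dv\la\hat\J,v\cdot\nabla\psi-2\Gamma(f^0,\psi)\ra,\quad\dv U^1=0,\\
U^1=\Lambda\,\partial_3U^0\quad\text{on }X_3=0 .
\end{cases}
\end{equation}

{\rm(ii)} Assume in addition to \eqref{wall} that
\begin{equation}\label{facet}
\text{in each unit ball, the part of the wall where $\alpha<1$ lies in at most $M$ planes.}
\end{equation}
If $S$ is replaced by a small multiple of itself, then such a family exists for small $\eps$, and $F\ge0$.
\end{theorem}

\begin{remark}
The wall enters the first two orders only through $\Lambda$. Up to $O(\eps^2)$, the field $U^0+\eps U^1$ satisfies the slip condition $U=\eps\Lambda\partial_3U$. For a flat wall with constant $\alpha$ one has $\Lambda=\mathrm{diag}(c_u,c_u,c_\theta)$, with the coefficients of \cite{HJW}. In general, $\Lambda_{i4}$ is the tangential flow caused by a normal heat flux, and $\Lambda_{4i}$ is the temperature jump caused by shear. We do not compute these entries for a particular wall.
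\end{remark}

\begin{remark}
Condition \eqref{facet} covers all diffusely reflecting Lipschitz walls. It also covers flat and faceted walls with any $\alpha$ as in \eqref{wall}. It is used only in Theorem \ref{T4}(ii), and we do not know whether it can be removed there. We do not treat unsteady flows, macroscopically curved walls, or vanishing $\alpha$.
\end{remark}

\subsection{History and motivation}
Maxwell \cite{Max} introduced his reflection law as a model of an uneven surface, and he used it to predict slip. The modern derivation of slip conditions goes through the planar Knudsen layer \cite{Sone,Aoki}. The theory of that layer was founded by Bardos--Caflisch--Nicolaenko \cite{BCN} and Coron--Golse--Sulem \cite{CGS}. Specular and diffuse reflection were treated in \cite{GPS} and \cite{HW}. He--Jiang--Wu \cite{HJW} handled $0<\alpha<1$ in weighted $L^\infty$ spaces and identified the slip coefficients in a formal expansion. See \cite{JLW} for other collision kernels.

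All these works assume a flat, uniform wall, so that the problem has one space variable. Real surfaces are often rough and chemically mixed on the scale of the mean free path. The three-dimensional half-space results we know \cite{SSZ,CCD} concern flat walls and perturbations that decay along them. The steady fluid limit of \cite{EGKM} concerns the leading order in a fixed smooth domain. Coupling between heat flux and tangential flow over structured walls has been studied in physics \cite{Don,WXXQ}. We know of no earlier proof that a slip law exists over such walls, even periodic ones.

For the Navier--Stokes equations with no slip on a rough wall, the analogous theory is well developed. J\"ager--Mikeli\'c \cite{JM} treated periodic walls. Basson--G\'erard-Varet \cite{BGV}, G\'erard-Varet \cite{GV} and Higaki--Lu--Zhuge \cite{HLZ} treated random ones. G\'erard-Varet--Masmoudi \cite{GVM} and Higaki--Prange--Zhuge \cite{HPZ} constructed boundary layers without structure assumptions.

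We borrow several ideas from this literature. The route from a large-scale Lipschitz estimate to Green's function bounds, and then to boundary layers, is that of \cite{HPZ}. It goes back to Avellaneda--Lin \cite{AL} and Armstrong--Smart \cite{AS}. The use of the ergodic theorem in a Poisson formula follows \cite{BGV}, and the resampling of one cell follows \cite{GV,HLZ}. On the kinetic side we use the classical reciprocity identity (see \cite{Tak}) and the double Duhamel iteration of \cite{Guo}.

\subsection{Notations}
Constants $c,C$ depend on $M$ and on the fixed parameters of the statement at hand. We write $B_R^+=B_R\cap\R^3_+$, $\check f(x,v)=f(x,-v)$ and $\D U=(\nabla u+\nabla u^T,\nabla\theta)$. Balls are centered in $\overline{\R^3_+}$, and a \emph{boundary ball} is centered on the plane. A \emph{rigid state} is a function $p_0+\mathsf r(x)\cdot\chi$ with $p_0$ constant and $\D\mathsf r=0$. It solves $v\cdot\nabla f+\L f=0$. We use the following classical facts.

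\emph{Collision operator} \cite{CIP,GPS}. We have $\Gamma(f,g)\in\N^\perp$, and $\Gamma(q,q)=\frac12\L(q^2)$ for $q\in\N$. Moreover,
\[
\la\L f,f\ra\ge c\|f^\perp\|_\nu^2,\qquad\|\L f\|_{1/\nu}\le C\|f^\perp\|_\nu,\qquad\|\Gamma(f,g)\|_{1/\nu}\le C\|f\|_\nu\|g\|_\nu .
\]

\emph{Ne\v cas and Korn inequalities} \cite{Gal,ACGK}. On a bounded Lipschitz domain,
\begin{equation}\label{korn}
\inf_c\|p-c\|_{L^2}\le C\|\nabla p\|_{H^{-1}},\qquad \inf_{\D\mathsf r=0}\|U-\mathsf r\|_{L^2}\le C\|\D U\|_{H^{-1}} .
\end{equation}
In particular, $\nabla p=\dv\sigma$ implies $\inf_c\|p-c\|_{L^2}\le C\|\sigma\|_{L^2}$. This constant is invariant under dilations, and it is uniform over the sets $B_R^+$.

\emph{Stokes system} \cite[Ch.~IV]{Gal}, \cite{KMT}. We use the interior and boundary regularity theory of
\begin{equation}\label{stokes}
-\kappa\Delta Z+\nabla\pi=\varphi,\qquad\dv Z=0 .
\end{equation}
For $\varphi\in C_c^\infty(\R^3_+;\R^4)$, the decaying solution that vanishes on the plane satisfies $|\nabla^kZ|\le C_{\varphi,k}\la x\ra^{-2-k}$ and $|\pi|\le C_\varphi\la x\ra^{-3}$. By the $L^2$ theory and the Hardy and trace inequalities,
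\begin{equation}\label{ZL2}
\|\nabla^2Z\|_{L^2}+\big\||x|^{-1}\nabla Z\big\|_{L^2}+\|(\nabla Z,\pi)\|_{L^4(\{x_3=0\})}\le C\|\varphi\|_{L^2}.
\end{equation}

\subsection{Difficulties and methodologies}
In one space variable the conservation laws fix the fluxes, and exponential decay follows. Here they only give a Stokes system with a kinetic error, and its effects have long range. Besides, $f$ has no $H^1$ bound, and the wall is too irregular to be flattened.

We work with the entropy dissipation in place of the Dirichlet integral. First we show that it controls $u$ and $\theta$ near the wall. Along a ray that hits the wall, small dissipation forces $f$ to be almost independent of the speed and of its sign. An element of $\N$ with this property is constant. Second, we use the identity $\la v,(\P f)^2\ra=2pu$ to prove a Caccioppoli inequality with the factor $R^{-2}$, although the equation has order one. Third, we compare the mollified fields with Stokes flows above a flat no-slip wall. These steps give sharp bounds for a localized source in Section \ref{S2}. Section \ref{S3} proves Theorems \ref{T1}--\ref{T3}, and Section \ref{S4} proves Theorem \ref{T4}.

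\section{The auxiliary problem with a localized source}\label{S2}
For a solution of \eqref{lin} define
\[
D(O)=\int_{O\cap\Omega}\|f^\perp\|_\nu^2+\int_{O\cap\partial\Omega}|f-P_\gamma f|_+^2,\qquad
\cE=D+G,\qquad d(x)=\cE(B_L(x))^{1/2},
\]
where $L=10\ell$. A subscript indicates the solution when this is needed. Fix an even $\eta\in C_c^\infty(B_1)$ of integral one. For $x_3\ge0$ let $\bar\phi(x)=\int\eta(y)\phi(x+e_3+y)\,dy$.

\subsection{Local coercivity}
Testing \eqref{lin} with $1$, $\chi$ and $\hat\J$ gives
\begin{gather}
\dv u=\la1,g\ra,\qquad \nabla p+\dv\la\J,f\ra=\la\chi,g\ra,\label{cons}\\
\kappa\D U-\tfrac23\kappa_1(\dv u)(I,0)+\la\J,f\ra+\dv T=\la\hat\J,g\ra,\qquad T=\la\hat\J\otimes v,f^\perp\ra .\label{const}
\end{gather}

\begin{lemma}\label{local}
Let $f$ solve \eqref{lin} in $B_L(x)$, with data that need not be compatible. Then:
\begin{itemize}
\item[(a)] $|\D\bar U(x)|+|\nabla\bar p(x)|+|\bar T(x)|\le Cd(x)$.
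\item[(b)] $[p-\bar p(x)](x)\le Cd(x)$ and $[f-\bar p(x)](x)\le C\|\bar U\|_{L^2(B_1^+(x))}+Cd(x)$.
\item[(c)] If $x_3\le2\ell$, then
\[
|\bar U(x)|+[f-\bar p(x)](x)+\|P_\gamma f-\bar p(x)\|_{L^2(\partial\Omega\cap B_\ell(x))}\le Cd(x).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{cons}--\eqref{const}, $\nabla p$ and $\D U$ are sums of moments of $g$, moments of $f^\perp$, and first derivatives of moments of $f^\perp$. This proves (a). By \eqref{korn}, it also shows that on a convex set $O\subset B_L^+(x)$ of fixed shape there is a rigid state $q=p_0+\mathsf r\cdot\chi$ with
\begin{equation}\label{rigid}
\|f-q\|_O\le Cd(x).
\end{equation}
If $x_3>2\ell$, take $O=B_\ell(x)$. Then $\bar p=p_0+O(d)$ and $\bar U=\mathsf r(\cdot+e_3)+O(d)$ on $B_1(x)$, which gives (b). If $x_3\le2\ell$, then (b) follows from (c). To prove (c) we take $O=\{z:|z'-x'|<5\ell,\ 0<z_3<6\ell\}$.

\textbf{Step 1. Rays toward the wall.} Let $z\in B_1(x',2)$, and let $\omega$ be a unit vector with $\omega_3<-\frac12$. The ray from $z$ in direction $\omega$ first meets the wall at $y=z+t\omega$, where $t\le\ell$. For $1\le|s|\le2$,
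\[
|f(z,s\omega)-P_\gamma f(y)|\le|f(y,s\omega)-P_\gamma f(y)|+\int_0^t|(g-\L f)(z+\tau\omega,s\omega)|\,d\tau .
\]
The boundary condition gives $|f-P_\gamma f|_-\le|f-P_\gamma f|_+ +|r|_-$. Since $dz=|\omega\cdot n|\,dy\,dt$, the right side above is $O(d)$ in $L^2(dz\,d\omega\,ds)$, for both signs of $s$.

By \eqref{rigid}, $q(z,s\omega)$ is therefore within $Cd$ of a function independent of $s$. It is a quadratic polynomial in $s$, and the coefficients of $s$ and $s^2$ are $(\mathsf r_1,\mathsf r_2,\mathsf r_3)\cdot\omega$ and $\mathsf r_4/2$. Hence the affine field $\mathsf r$ is $O(d)$, and $\|f-p_0\|_O\le Cd$.

\textbf{Step 2. Rays leaving the wall.} Let $\mathcal C=\{v:v_3>2M|(v_1,v_2)|\}$. A ray from $z\in\overline\Omega\cap B_\ell(x)$ in a unit direction $\omega\in\mathcal C$ stays in $\Omega$, and $z+t\omega\in O$ for $\ell\le t\le2\ell$. Integrate the equation along this ray and average in $t$. We find that $f-p_0=O(d)$ in $L^2$ on
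\[
(\Omega\cap B_\ell(x))\times\{v\in\mathcal C:1\le|v|\le2\}.
\]
Now $f^\perp=O(d)$, and an element of $\N$ is controlled by its values on any open set. Thus $[f-p_0](x)\le Cd$.

At wall points these directions are incoming, and $|\omega\cdot n|\ge c$. So the same argument bounds the incoming trace of $f-p_0$ on these velocities, and hence it bounds $P_\gamma f-p_0$. Finally, $\bar p(x)-p_0$ and $\bar U(x)$ are averages of moments of $f-p_0$ in $B_\ell(x)$.
\end{proof}

We record some consequences. Let $\omega$ be a unit vector with $\omega_3\le-\frac34$, and let $t=x_3/|\omega_3|$. The derivatives of $\bar u\cdot\omega$ and $\bar\theta$ in direction $\omega$ are bounded by $|\D\bar U|$. Therefore
\begin{equation}\label{ray}
|\bar u(x)\cdot\omega|+|\bar\theta(x)|\le Cd(x+t\omega)+C\int_0^td(x+\tau\omega)\,d\tau .
\end{equation}
Where $g\in\N^\perp$, the mollified form of \eqref{cons} and Ne\v cas' inequality give
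\begin{equation}\label{pbar}
\inf_c\|\bar p-c\|_{L^2(B_R^+)}\le C\|d\|_{L^2(B_R^+)} .
\end{equation}
Integrate the square of Lemma \ref{local}(b) over $B^+_{R+\ell}$ and use \eqref{pbar}. For compatible data this gives
\begin{equation}\label{pf}
\begin{aligned}
\inf_c\|p-c\|_{B_R}&\le C\cE(B_{R+2L})^{1/2},\\
\inf_c\|f-c\|_{B_R}&\le C\|\bar U\|_{L^2(B_{R+L}^+)}+C\cE(B_{R+2L})^{1/2}.
\end{aligned}
\end{equation}
With \eqref{ray} for three independent directions, we get a Poincar\'e inequality on boundary balls:
\begin{equation}\label{poinc}
\|\bar U\|_{L^2(B_R^+)}+\inf_c\|f-c\|_{B_R}\le CR\,\cE(B_{4R})^{1/2}\qquad(R\ge4L).
\end{equation}

\subsection{Uniform estimates at large scales}
In this subsection the data are compatible. For balls with a fixed center put
\[
E(R)^2=R^{-3}\cE(B_R),\qquad\mathfrak g(R)^2=R^{-3}G(B_R),\qquad N(R)^2=R^{-5}\|\bar U\|_{L^2(B_R^+)}^2 .
\]

\begin{lemma}[Caccioppoli inequality]\label{cacc}
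If $f$ solves \eqref{lin} in $B_{2R}$, then
\[
D(B_R)\le CR^{-2}\|f\|_{B_{2R}}^2+CG(B_{2R}).
\]
If it solves \eqref{lin} in $B_{4R}$ and $R\ge L$, then
\begin{equation}\label{C}
E(R)\le CN(4R)+CR^{-1}E(4R)+C\mathfrak g(4R).
\end{equation}
\end{lemma}

\begin{proof}
We have $|\mathcal Bf-P_\gamma f|_-=(1-\alpha)|f-P_\gamma f|_+$, and both differences are orthogonal to constants. Hence, for any $r$,
\begin{equation}\label{bdry}
|f|_+^2-|\mathcal Bf+r|_-^2\ge c|f-P_\gamma f|_+^2-C|r|_-^2-2(r,1)_-P_\gamma f .
\end{equation}
Let $R\le s<t\le2R$. Choose a cutoff $\phi\ge0$ that equals $1$ on $B_s$ and is supported in $B_{(s+t)/2}$. Green's formula and \eqref{bdry} give
\[
D(B_s)\le C\Big|\int_\Omega\nabla\phi\cdot\la v,f^2\ra\Big|+CG(B_{2R}).
\]
If $t-s\le4L$, the integral is at most $C(t-s)^{-2}\|f\|_{B_{2R}}^2$.

Suppose that $t-s>4L$. Since $\la v,(\P f)^2\ra=2pu$, we have $|\la v,f^2\ra-2pu|\le C\|f\|_\nu\|f^\perp\|_\nu$. Conservation of mass gives $\int\nabla\phi\cdot u=0$, so any constant may be subtracted from $p$. By \eqref{pf}, the integral is then at most $C(t-s)^{-1}\|f\|_{B_{2R}}\cE(B_t)^{1/2}$. In both cases
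\[
D(B_s)\le\tfrac12D(B_t)+C(t-s)^{-2}\|f\|_{B_{2R}}^2+CG(B_{2R}).
\]
The iteration lemma \cite[Ch.~V, Lemma 3.1]{Gia} removes the first term on the right. To get \eqref{C}, apply the result to $f-c$ and use \eqref{pf}.
\end{proof}

\begin{lemma}[Approximation]\label{approx}
Let $f$ solve \eqref{lin} in $B_{4R}$, with $R\ge L$. Suppose that $B_{4R}$ is a boundary ball or is contained in $\R^3_+$. Then there is a solution $V$ of \eqref{stokes} in $B_R^+$ with $\varphi=0$, vanishing on the plane in the first case, such that
\[
R^{-5/2}\|\bar U-V\|_{L^2(B_R^+)}\le CR^{-1/2}E(4R)+C\mathfrak g(4R).
\]
\end{lemma}

\begin{proof}
By \eqref{cons}--\eqref{const}, the smooth field $\bar U$ satisfies
\begin{equation}\label{moll}
-\kappa\Delta\bar U+\nabla\bar p=\dv\big(\dv\bar T-\la\hat\J,\bar g\ra\big),\qquad\dv\bar U=0 .
\end{equation}
Let $O$ be a dilate of a fixed smooth domain, with $B_{3R/2}^+\subset O\subset B_{2R}^+$. We define boundary values $b$ on $\partial O$. In the interior case put $b=0$. In the boundary case let $b$ be a cutoff of $\bar U$ on the flat part, equal to $\bar U$ within distance $R$ of the center. Add a multiple of a dilated bump on the curved part to make the total flux zero. The area of $\partial O$ in any ball of radius $L$ is bounded, so Lemma \ref{local} gives
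\[
\|b\|_{L^2(\partial O)}+\|\bar T\|_{L^2(\partial O)}+\|\bar T\|_{L^2(O)}\le C\cE(B_{4R})^{1/2}.
\]
Let $W$ solve the system \eqref{moll} in $O$ with boundary values $b$, and put $V=\bar U-W$.

To estimate $W$, solve \eqref{stokes} in $O$ with $\varphi=W$, $Z|_{\partial O}=0$ and $\int_O\pi=0$. By $H^2$ regularity and scaling,
\[
\|\nabla^2Z\|_{L^2}+R^{-1}\|\nabla Z\|_{L^2}+R^{-1/2}\|(\nabla Z,\pi)\|_{L^2(\partial O)}\le C\|W\|_{L^2}.
\]
Test the equation for $W$ with $Z$, and move all derivatives from $W$, $\bar T$ and $\bar g$ to $Z$. The result is $\|W\|_{L^2}\le CR^{1/2}\cE(B_{4R})^{1/2}+CR\,G(B_{4R})^{1/2}$.
\end{proof}

Let $a_V$ be the affine Taylor polynomial of such a field $V$ at the center $x_0$. Stokes regularity gives
\begin{equation}\label{taylor}
|\nabla a_V|+R\,|x-x_0|^{-2}|(V-a_V)(x)|\le CR^{-5/2}\|V\|_{L^2(B_R^+)}\qquad(x\in B_{R/2}^+).
\end{equation}
In the boundary case $a_V=x_3\xi$, and $\xi\in\HH$ because $\dv V=0$.

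\begin{proposition}[Lipschitz estimate]\label{lip}
If $f$ solves \eqref{lin} with zero data in $B_R$, then $E(\rho)\le CE(R)$ for $1\le\rho\le R$.
\end{proposition}

\begin{proof}
First let $B_R$ be a boundary ball or be contained in $\R^3_+$. In the first case let $\mathcal A=\{x_3\xi:\xi\in\HH\}$. In the second let $\mathcal A$ consist of all divergence-free affine fields. Put
\[
H(\rho)=\min_{a\in\mathcal A}\rho^{-5/2}\|\bar U-a\|_{L^2(B_\rho^+)},
\]
with minimizer $a_\rho$. Fix a large $\rho_*$, and let $E^*=\sup_{\rho_*\le\rho\le R}E(\rho)$. We may assume $R\ge16\rho_*$.

Apply Lemma \ref{approx} at radius $\rho$, and apply \eqref{taylor} to $V-a_\rho$. For a small fixed $\lambda$ we get
\[
H(\lambda\rho)\le\tfrac12H(\rho)+C\rho^{-1/2}E^*\qquad(\rho_*\le\rho\le R/4).
\]
Also $|\nabla a_{\rho'}-\nabla a_\rho|+H(\rho')\le CH(\rho)$ for $\lambda\rho\le\rho'\le\rho$. At $\rho=R/4$ we have $H+|\D a_\rho|\le CE(R)$. This follows from \eqref{poinc} in the boundary case, and from Lemma \ref{local}(a) and the Korn--Poincar\'e inequality in the interior case. Summing over the scales gives
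\[
H(\rho)+|\D a_\rho|\le CE(R)+C\rho_*^{-1/2}E^*\qquad(\rho_*\le\rho\le R/4).
\]
In the boundary case the left side controls $N(\rho)$. In the interior case it does so after we subtract a rigid state from $f$, which leaves $E$ unchanged. Now \eqref{C} gives $E^*\le CE(R)+C\rho_*^{-1/2}E^*$, and we absorb the last term. The range $1\le\rho\le\rho_*$ follows by monotonicity of $\cE$.

For a general center $x$, use the interior case at radii below $\min(x_3,R/4)$. At radii between $x_3$ and $R/4$, use $B_\rho(x)\subset B_{2\rho}(x',0)$ and the boundary case in $B_{R/2}(x',0)$.
\end{proof}

\subsection{Existence and decay}
\begin{proposition}\label{green}
Let the data be supported in $B_\ell(y)$, with $G(\R^3)\le1$. Assume either that they are compatible, or that $y_3=0$ and
\begin{equation}\label{mass}
\int_\Omega\la g,1\ra+\int_{\partial\Omega}(r,1)_-=0 .
\end{equation}
Then \eqref{lin} has a solution such that
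\begin{equation}\label{decay}
d(x)\le\frac C{\la x-y\ra^3},\qquad|\bar U(x)|\le C\frac{\min(\la x_3\ra,\la x-y\ra)}{\la x-y\ra^3},\qquad|\bar p(x)|\le\frac C{\la x-y\ra^{5/2}} .
\end{equation}
In particular, $[f](x)\le C\la x-y\ra^{-2}$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Finite dissipation.} We construct a solution with $\cE(\R^3)\le CG(\R^3)$. In this step compatible data may have any support. For $\epsilon\in(0,1)$ consider
\[
\epsilon f+v\cdot\nabla f+\L f=g,\qquad(1+\epsilon)f=\mathcal Bf+r\quad\text{for }v\cdot n<0 .
\]
If $K$ is omitted, this problem is solved in $L^2$ by a Neumann series in the number of reflections. Since $K$ is bounded and $\nu-aK\ge0$ for $0\le a\le1$, the method of continuity restores $K$, as in \cite{HJW}. By \eqref{bdry},
\[
\epsilon\int_\Omega\la f,f\ra+\epsilon\int_{\partial\Omega}|f|_-^2+cD(\R^3)\le CG(\R^3)+\int_\Omega\la g,\P f\ra+\int_{\partial\Omega}(r,1)_-P_\gamma f .
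\]
For compatible data the last two terms vanish. Under \eqref{mass}, we may replace $f$ by $f-\bar p(y)$ in them. We then apply Lemma \ref{local}(c) with the data $(g-\epsilon f,r-\epsilon f)$ and absorb. In both cases the left side is at most $CG(\R^3)$.

It follows that $\epsilon f\to0$ in $L^2$, in the bulk and at the wall. By Lemma \ref{local} and \eqref{ray}, the functions $f-\bar p(0)$ and their traces are locally bounded in $L^2$. A weak limit is the required solution.

\textbf{Step 2. Reciprocity.} Let $f_1,f_2$ be two such solutions with compactly supported data. We claim that
\begin{equation}\label{recip}
\int_\Omega\la g_1,\check f_2\ra+\int_{\partial\Omega}(r_1,\check f_2)_-=\int_\Omega\la g_2,\check f_1\ra+\int_{\partial\Omega}(r_2,\check f_1)_- .
\end{equation}
By the symmetry of $\L$ and $\mathcal B$, the field $Y=\la v,f_1\check f_2\ra$ satisfies
\[
\dv Y=\la g_1,\check f_2\ra-\la g_2,\check f_1\ra,\qquad Y\cdot n=(r_2,\check f_1)_--(r_1,\check f_2)_- .
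\]
So we must show that $\int\nabla\phi_R\cdot Y\to0$, where $\phi_R$ is a cutoff at radius $R\to\infty$.

We have $Y=p_2u_1-p_1u_2$ up to terms bounded by $(|U_i|+\|f_i^\perp\|_\nu)\|f_j^\perp\|_\nu$. The total mass of each source is zero, so constants may be subtracted from $p_1$ and $p_2$. By Ne\v cas' inequality on half-shells, the pressures are then bounded in $L^2(\operatorname{supp}\nabla\phi_R)$. Hardy's inequality and \eqref{ray} give $\bar U_i/\la x_3\ra\in L^2$. Hence $\|U_i\|_{L^2(\Omega\cap B_{2R})}=o(R)$, and \eqref{recip} follows.

\textbf{Step 3. Decay of the dissipation.} Let $R=|x-y|/2\ge10L$. Let $f_2$ be the solution from Step 1 with the compatible data
\[
g_2=\mathbf 1_{B_R(x)}\L\check f,\qquad r_2=\mathbf 1_{B_R(x)}(\check f-P_\gamma f).
\]
Then $\cE_{f_2}(\R^3)\le CD_f(B_R(x))$. Take $f_1=f$ in \eqref{recip}. The right side is at least $cD_f(B_R(x))$. The left side is at most $Cd_{f_2}(y)$. This is immediate for compatible data, and it follows from Lemma \ref{local}(c) under \eqref{mass}.

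Proposition \ref{lip}, applied to $f_2$ in $B_R(y)$, gives $d_{f_2}(y)\le CR^{-3/2}D_f(B_R(x))^{1/2}$. Thus $D_f(B_R(x))\le CR^{-3}$. The same proposition, applied to $f$ in $B_R(x)$, gives $d(x)\le CR^{-3}$.

\textbf{Step 4. The fluid part.} Fix four directions allowed in \eqref{ray}, any three of which are independent. At least three of them make an angle $\ge c$ with $y-x$. For these, $|x+\tau\omega-y|\ge c(|x-y|+\tau)$. So \eqref{ray} gives the bound for $\bar U$.

By \eqref{pbar}, the mean oscillation of $\bar p$ on $B_\rho^+(x)$ is $O(R^{-3})$ for $\rho\le R$. Chaining the balls $B_R^+(x)$ shows that the means of $\bar p$ on them converge at rate $R^{-3}$ as $x\to\infty$. We subtract their limit from $f$. Summing over dyadic $\rho\in[1,R]$ and using $|\nabla\bar p|\le Cd$ gives $|\bar p(x)|\le CR^{-3}\log R$. The gradient bound also covers $R<10L$. The last assertion follows from Lemma \ref{local}(b).
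\end{proof}

\section{Proof of the main results}\label{S3}
\subsection{Linear problem: proof of Theorem \ref{T1}}
Cut the data, by indicator functions of $x$, into compatible pieces supported in the balls $B_\ell(y)$ with $y\in\Z^3$, $y_3\ge0$. Add the solutions given by Proposition \ref{green}. For fixed $y_3$, the sums over $y'$ of the three bounds in \eqref{decay} are at most
\[
C\la x_3-y_3\ra^{-1},\qquad C\log\Big(2+\frac{\la x_3\ra}{\la x_3-y_3\ra}\Big)\le C\log(2+y_3),\qquad C\la x_3-y_3\ra^{-1/2}.
\]
By \eqref{data} and Lemma \ref{local}, the series converges locally together with its traces, and
\begin{equation}\label{bounds}
[f]\le C,\qquad d(x)\le C\la x_3\ra^{-1},\qquad[p](x)\le C\la x_3\ra^{-1/2}.
\end{equation}
A bounded solution with zero data has $E(R)\le C/R$ by Lemma \ref{cacc}. Then $D=0$ by Proposition \ref{lip}, and the solution is constant by \eqref{poinc}. This proves (i).

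The data of $\Psi_\xi$ are compatible, because $J_\xi$ and $\hat J_\xi$ lie in $\N^\perp$. They cancel the errors made by the first two terms of \eqref{Phi}, since $(x_3)_+=0$ on the wall. So $\Phi_\xi$ is a solution with zero data. By \eqref{bounds},
\begin{equation}\label{Phib}
\bar U_{\Phi_\xi}=x_3\xi+O(|\xi|),\qquad E_{\Phi_\xi}(\rho)\le C|\xi|\quad(\rho\ge1).
\end{equation}

\begin{lemma}\label{step}
Let $0<\mu<1$. There are $\lambda\in(0,\frac1{32})$ and $\rho_*\ge16L$ with the following property. If $f$ solves \eqref{lin} with compatible data in a boundary ball $B_\rho$, $\rho\ge\rho_*$, then for some $\xi\in\HH$,
\[
|\xi|\le CE_f(\rho),\qquad E_{f-\Phi_\xi}(\lambda\rho)\le\tfrac12\lambda^\mu E_f(\rho)+C\mathfrak g(\rho).
\]
\end{lemma}

\begin{proof}
Take $V$ from Lemma \ref{approx} with $R=\rho/4$. By \eqref{poinc}, $R^{-5/2}\|V\|_{L^2}\le CE_f(\rho)$. Define $\xi$ by $a_V=x_3\xi$. Then \eqref{taylor} and \eqref{Phib} give the bound on $\xi$, and
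\[
N_{f-\Phi_\xi}(4\lambda\rho)\le C\lambda E_f(\rho)+C_\lambda\big(\rho^{-1/2}E_f(\rho)+\mathfrak g(\rho)\big).
\]
Also $E_{f-\Phi_\xi}(4\lambda\rho)\le C_\lambda E_f(\rho)$. Insert these bounds in \eqref{C} at radius $\lambda\rho$. Choose $\lambda$ small, and then $\rho_*$ large.
\end{proof}

Now let $f$ have zero data and $[f]=O(\la x\ra^s)$, where we may assume $1<s<2$. Lemma \ref{cacc} gives $E_f(R)=O(R^{s-1})$. Take $\mu>s-1$, iterate Lemma \ref{step} down from radius $\lambda^{-k}\rho$, and let $k\to\infty$. We obtain $\inf_\xi E_{f-\Phi_\xi}(\rho)=0$ for every large $\rho$.

Since $[\Phi_\xi^\perp+\hat J_\xi](x)\le C|\xi|/\la x_3\ra$, the map $\xi\mapsto E_{\Phi_\xi}(\rho)$ is a norm for large $\rho$. Hence the infimum is attained at one $\xi$, which does not depend on $\rho$. By \eqref{poinc}, $f-\Phi_\xi$ is constant. \qed

\subsection{Random walls: proof of Theorem \ref{T2}}
The solution is measurable in the wall and the data, being obtained from them by series and limits. It is stationary by uniqueness. For a stationary field let $\M\phi(x_3)=\E\int_{[0,1]^2}\phi\,dx'$.

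A balance law with stationary terms can be averaged as follows. Multiply it by a horizontal cutoff of radius $R$, take expectations, divide by $R^2$, and let $R\to\infty$. The horizontal fluxes disappear. For example, conservation of mass gives $\M u_3=0$ for $x_3\ge0$.

\textbf{Step 1. A Poisson formula.} Multiply \eqref{lin} in $\R^3_+$ by $\operatorname{sgn}(v_3)f$ and a cutoff. For boundary balls this gives
\begin{equation}\label{trace}
\int_{B_1\cap\{x_3=0\}}\la|v_3|,f^2\ra\le C\|f\|_{B_2}^2+CG(B_2).
\end{equation}
We can thus define fields $\beta[f]\in\HH$ and $\beta_0[f]\in\R$ on the plane by
\[
\zeta\cdot\beta[f]=\la v_3\hat J_\zeta,f\ra\quad(\zeta\in\HH),\qquad\beta_0[f]=\la v_3,f\ra .
\]
Both vanish when $f$ is constant.

Let $\varphi\in C_c^\infty(\R^3_+;\R^4)$, let $(Z,\pi)$ be the half-space solution of \eqref{stokes}, and put $\hat Z=\hat\J:\nabla Z$. Since $\L\hat Z=v\cdot\nabla(Z\cdot\chi)$ and $\la\P f,v\cdot\nabla\hat Z\ra=U\cdot\kappa\Delta Z$, we have
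\[
\big\la f,(\L-v\cdot\nabla)(Z\cdot\chi+\hat Z-\pi)\big\ra=U\cdot\varphi-\la f^\perp,v\cdot\nabla\hat Z\ra .
\]
On the plane, $\partial_3Z\in\HH$ and $\hat Z=\hat J_{\partial_3Z}$. Green's formula in $\R^3_+$ therefore gives
\begin{equation}\label{poisson}
\int_{\R^3_+}U\cdot\varphi=\int_{\R^3_+}\big(\la g,\hat Z\ra+\la f^\perp,v\cdot\nabla\hat Z\ra\big)+\int_{x_3=0}\big(\beta[f]\cdot\partial_3Z-\beta_0[f]\pi\big).
\end{equation}
There is no term at infinity. Indeed, a cutoff at radius $R$ costs at most $CR^{-3}\int_{B_{2R}^+}(|p|+\|f^\perp\|_\nu+R^{-1}\|f\|_\nu)$, and this tends to zero by \eqref{bounds}.

\textbf{Step 2. Convergence.} Define $U^\infty\in\HH$ by
\begin{equation}\label{Uinf}
\zeta\cdot\kappa U^\infty=\zeta\cdot\M\beta[f]+\int_0^\infty\M\la\hat J_\zeta,g\ra\,dx_3\qquad(\zeta\in\HH).
\end{equation}
Apply \eqref{poisson} to $R^{-3}\varphi(x/R)$, for which $Z$ becomes $R^{-1}Z(x/R)$. By \eqref{bounds}, the term with $f^\perp$ is $O(R^{-1}\log R)$. In the term with $g$, we may replace $\nabla Z$ by its value on the plane, at a cost $O(R^{-1})$ by \eqref{data}.

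What remains is an integral over the plane. It pairs stationary fields, which are uniformly locally square integrable, with dilates of functions that decay like $|x'|^{-3}$. By the ergodic theorem \cite[Ch.~7]{JKO}, almost surely the rescaled fields converge weakly to their means. As $\M\beta_0[f]=0$, we get
\[
\int U(Rx)\cdot\varphi(x)\,dx\longrightarrow\int_{x_3=0}\kappa U^\infty\cdot\partial_3Z=\int U^\infty\cdot\varphi .
\]
The last equality is \eqref{poisson} for the function $U^\infty\cdot\chi$.

By \eqref{bounds}, the fields $\bar U(R\,\cdot)$ and their strains are bounded on compact subsets of $\R^3_+$. Korn's inequality bounds these fields in $W^{1,4}_{\rm loc}$, so they converge to $U^\infty$ locally uniformly. Lemma \ref{local}(b), applied to $f-U^\infty\cdot\chi$, gives (i).

\textbf{Step 3. The expectation.} The function $\M f$ solves the planar equation for $x_3>0$. Its fluxes $\la J_\zeta,\M f\ra$ and $\M p+\la\J_{33},\M f\ra$ are constant, and they vanish by \eqref{bounds}. It follows that $\partial_3\la v_3\hat J_\zeta,\M f\ra=\la\hat J_\zeta,\M g\ra$. Together with \eqref{JJ}, \eqref{bounds} and \eqref{Uinf}, this gives
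\[
[\M f-U^\infty\cdot\chi](x)\le C/x_3\qquad(x_3\ge L).
\]
The function $\E f$ is a $\Z^2$-periodic solution in $\R^3_+$, with source $\E g$. By \eqref{rigid}, it is within $C/x_3$ of a rigid state on $B_\ell(x)$. Periodicity in two directions forces the angular velocity of this state to be $O(1/x_3)$. Hence $[\E f-U^\infty\cdot\chi](x)\le C/x_3$ as well.

\textbf{Step 4. Fluctuations.} Change $\omega_j$ alone, and mark the new objects with a tilde. Let $\phi$ vanish on $B_{2M}(j,0)$ and equal $1$ outside $B_{3M}(j,0)$. The two walls agree on $\operatorname{supp}\phi$. So $\tilde f-\phi f$ solves \eqref{lin} on $\tilde\Omega$, with data
\[
(\tilde g-\phi g,\ \tilde r-\phi r)+(-f\,v\cdot\nabla\phi,\ 0).
\]
The first pair is compatible and is supported in $|x'-j|\le3M$. The second satisfies \eqref{mass}, because $\int u\cdot\nabla\phi=0$. By Proposition \ref{green} and uniqueness, for $x_3\ge L$,
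\[
[\tilde f-f](x)\le c_j:=C\sum_{k\ge0}\la k\ra^{-3}\la x-(j,k)\ra^{-2},\qquad\sum_jc_j^2\le Cx_3^{-2}.
\]
Orthogonality of martingale differences gives $\E[f-\E f](x)^2\le Cx_3^{-2}$. The bounded differences inequality \cite{McD} says that $[f-\E f](x)$ exceeds its mean by $\tau$ with probability at most $\exp(-2\tau^2/\sum c_j^2)$. With Step 3, this proves the bound in (ii). For $x_3\le L$ that bound follows from \eqref{bounds}.

For sharpness take $h=0$, $\alpha=1$ and $g=0$. Let $r=\omega_j(\chi_4+\frac12)$ on $j+[0,1)^2$, where the $\omega_j$ are independent random signs. Then $\bar\theta(x)=\sum_j\omega_j\theta_j$, with $|\theta_j|\le Cx_3|x-(j,0)|^{-3}$ by \eqref{decay}. When all signs are $+$, the solution is $\chi_4$, so $\sum\theta_j=1$. Thus some $Cx_3^2$ of the $\theta_j$ add up to at least $\frac12$. By Cauchy--Schwarz, the variance $\sum\theta_j^2$ is at least $cx_3^{-2}$.

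\textbf{Step 5. The slip matrix.} Let $\mathsf s=\mathrm{diag}(1,1,1,-1)$. At height $t\to\infty$,
\[
\Phi_\xi=(t\xi+\Lambda\xi)\cdot\chi-\hat J_\xi+o(1),\qquad\check\Phi_\zeta=-\mathsf s(t\zeta+\Lambda\zeta)\cdot\chi-\hat J_{\mathsf s\zeta}+o(1).
\]
The errors tend to zero in mean square, after averaging over a unit interval of heights. In the mean fluxes below, their products with the terms of size $t$ vanish exactly, because $\la J_\zeta,\M\Psi_\xi\ra=0$ by Step 3.

The field $\la v,\Phi_\xi\check\Phi_\zeta\ra$ is divergence free and has no flux through the wall, as in the proof of \eqref{recip}. Its mean vertical flux is therefore zero. Letting $t\to\infty$ and using \eqref{JJ}, we get $\xi\cdot\mathsf s\kappa\Lambda\zeta=\zeta\cdot\mathsf s\kappa\Lambda\xi$. This is \eqref{onsager}.

In the same way, $-\frac12\M\la v_3,\Phi_\xi^2\ra=\xi\cdot\kappa(t\xi+\Lambda\xi)+o(1)$. The left side is the mean dissipation below height $t$. Above the plane we have $\M\la\L\Phi_\xi,\Phi_\xi\ra=\xi\cdot\kappa\xi+\M\la\L\Psi_\xi,\Psi_\xi\ra$. Hence, with all integrals restricted to $x'\in[0,1]^2$,
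\[
\xi\cdot\kappa\Lambda\xi=\E\Big(\int_{x_3>0}\la\L\Psi_\xi,\Psi_\xi\ra+\int_{h<x_3<0}\la\L\Phi_\xi,\Phi_\xi\ra+\int_{\partial\Omega}\tfrac{\alpha(2-\alpha)}2|\Phi_\xi-P_\gamma\Phi_\xi|_+^2\Big).
\]
Suppose that this vanishes. Then above the plane $\Psi_\xi$ is a bounded rigid state, that is, a fixed $q\in\N$. Moreover, $\Phi_\xi-(x_3)_+\xi\cdot\chi$ is constant along characteristics in $\Omega$, and its incoming trace does not depend on $v$. Following rays in the cone $\mathcal C$, we see that $q-\hat J_\xi$ is constant on $\mathcal C$. By isotropy of $\L$, this function is a polynomial on each sphere $|v|=\mathrm{const}$. So it is constant everywhere. Thus $\hat J_\xi\in\N$, and $\xi=0$. \qed

\subsection{Nonlinear problem: proof of Theorem \ref{T3}}
The data $g=\Gamma(f,f)$, $r=0$ are compatible, and $\|g\|_{1/\nu}\le CR^{-2}$. Lemma \ref{cacc} gives $E_f(R/2)\le CR^{-2}$.

For any constant $c$ we have $g=\Gamma(f+c,f-c)$. The optimal constant in \eqref{poinc} is an average of $f$, so it is $O(1/R)$. Therefore
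\begin{equation}\label{gsmall}
\mathfrak g(\rho)\le C(\rho/R)\,E_f(4\rho)\qquad(4L\le\rho\le R/4).
\end{equation}
Take $\lambda$ and $\rho_*$ from Lemma \ref{step}, and let $\delta\le\lambda/2$ be small. We may assume $\delta R\ge\rho_*$, since otherwise \eqref{law} holds with $c=0$ and $\xi=0$. Put
\[
\rho_k=\lambda^k\delta R,\qquad E_0=\max\{E_f(\rho_{-1}),E_f(\rho_0)\}\le C_\delta R^{-2}.
\]
Starting from $\xi_0=0$, we construct $\xi_k\in\HH$ such that
\begin{equation}\label{ind}
E_{f-\Phi_{\xi_k}}(\rho_k)\le\lambda^{\mu k}E_0,\qquad|\xi_k-\xi_{k-1}|\le C\lambda^{\mu k}E_0 .
\end{equation}
Suppose that this holds up to $k$, and that $\rho_k\ge\rho_*$. Then $E_f(\rho_{k-1})\le CE_0$ by \eqref{Phib}. So \eqref{gsmall} gives $\mathfrak g(\rho_k)\le C\delta\lambda^kE_0$, with $C$ independent of $\delta$ and $k$. Apply Lemma \ref{step} to $f-\Phi_{\xi_k}$, and add the resulting vector to $\xi_k$. If $\delta$ is small, this proves \eqref{ind} for $k+1$.

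Let $\xi$ be the last vector constructed. Then $|\xi|\le CR^{-2}$, and
\[
E_{f-\Phi_\xi}(\rho)\le CR^{-2}(\rho/R)^\mu\qquad(1\le\rho\le R/2).
\]
For $4L\le\rho\le R/8$, inequality \eqref{poinc} gives \eqref{law} with a constant $c_\rho$ in place of $c$. Since $|c_{2\rho}-c_\rho|\le CR^{-2-\mu}\rho^{1+\mu}$, we may use $c=c_{4L}$ for all these radii. Smaller radii follow by monotonicity. For $\rho\ge R/8$, each of $f$, $c$ and $\Phi_\xi$ is $O(1/R)$ in mean square. \qed

\section{Application to fluid limits}\label{S4}
\subsection{The slip condition: proof of Theorem \ref{T4}(i)}
We use the Poisson formula \eqref{poisson}, and we evaluate its boundary term by Theorem \ref{T3}.

\textbf{Step 1. Bounds.} We have $\|f\|_{\R^3}<\infty$ and $G(\R^3)\le C\eps$. Let $R\to\infty$ in Lemma \ref{cacc} and in \eqref{pf}. This shows that $\psi^\eps=\eps^{-1}(f^\eps)^\perp$ and $\eps^{-1}p^\eps$ are bounded in $L^2(\R^3_+)$, with the norm $\|\cdot\|_\nu$ in $v$.

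Let $X_0$ lie on the plane. Theorem \ref{T3} applies in the ball with center $X_0/\eps$ and radius $R=c\la X_0\ra/\eps$, which avoids the source. Write the resulting vector as $\eps^2\xi^\eps(X_0)$, so that $|\xi^\eps(X_0)|\le C\la X_0\ra^{-2}$. Put $\beta^\eps=\eps^{-2}\beta[f](\cdot/\eps)$. By \eqref{law}, \eqref{gsmall} and \eqref{trace},
\begin{equation}\label{beta}
\beta^\eps=\beta[\Phi_{\xi^\eps(X_0)}](\cdot/\eps)+O(\eps^\mu\la X_0\ra^{-2})
\end{equation}
in mean square on the disc of radius $\eps$ about $X_0$. The same holds for $\beta_0^\eps=\eps^{-2}\beta_0[f](\cdot/\eps)$. In particular, both fields are bounded in $L^{4/3}(\R^2)$.

\textbf{Step 2. Leading order.} We have $\la\hat\J,\Gamma(\P f^\eps,\P f^\eps)\ra=\frac12\la\J,(\P f^\eps)^2\ra=\mathcal Q(U^\eps,U^\eps)$. In the variable $X$, formula \eqref{poisson} becomes
\begin{equation}\label{macro}
\int U^\eps\cdot\varphi=\int\big(\mathcal Q(U^\eps,U^\eps)+\la\hat\J,S\ra\big):\nabla Z+\eps\,\mathcal W^\eps(\varphi),
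\end{equation}
where
\[
\mathcal W^\eps(\varphi)=\int\Big(\la\Gamma(f^\eps+\P f^\eps,\psi^\eps),\hat Z\ra+\la\psi^\eps,v\cdot\nabla\hat Z\ra\Big)+\int_{X_3=0}\big(\beta^\eps\cdot\partial_3Z-\beta_0^\eps\pi\big).
\]
By Step 1 and \eqref{ZL2}, $|\mathcal W^\eps(\varphi)|\le C\|\varphi\|_{L^2}$. Subtract \eqref{macro} for two values $\eps,\eps'$, and use \eqref{ZL2} again. This gives
\[
\|U^\eps-U^{\eps'}\|_{L^2}\le C\delta_0\|U^\eps-U^{\eps'}\|_{L^2}+C(\eps+\eps').
\]
For small $\delta_0$ we conclude that $\|U^\eps-U^0\|_{L^2}\le C\eps$. The limit $U^0$ is the weak solution of \eqref{NSF}. It is unique in this class by the same estimate, and it is smooth up to the plane by Stokes regularity.

Consequently $f^\eps\to f^0$ in $L^2$. The equation $\L\psi^\eps=\Gamma(f^\eps,f^\eps)+S-v\cdot\nabla f^\eps$ then shows that $\psi^\eps\rightharpoonup\psi$.

\textbf{Step 3. First order.} By \eqref{law}, for small $t\ge\eps$,
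\[
t^{-3/2}\|U^\eps-X_3\xi^\eps(X_0)\|_{L^2(B_t^+(X_0))}\le C(t^{1+\mu}+\eps).
\]
Let $\eps\to0$ and then $t\to0$. We find that $\xi^\eps\to\partial_3U^0$ locally uniformly on the plane. By \eqref{JJ} and \eqref{Uinf}, $\M\beta[\Phi_\xi]=\kappa\Lambda\xi$. Also $\M\beta_0[\Phi_\xi]=0$. So \eqref{beta} and the ergodic theorem give, almost surely,
\[
\beta^\eps\rightharpoonup\kappa\Lambda\partial_3U^0,\qquad\beta_0^\eps\rightharpoonup0\qquad\text{in }L^{4/3}(\R^2).
\]
Subtract from \eqref{macro} its limit, and divide by $\eps$. Every weak limit $U^1$ of $\eps^{-1}(U^\eps-U^0)$ satisfies
\begin{equation}\label{vw}
\int U^1\cdot\varphi=\int\Big(2\mathcal Q(U^0,U^1)+\la\hat\J,2\Gamma(f^0,\psi)-v\cdot\nabla\psi\ra\Big):\nabla Z+\int_{X_3=0}\kappa\Lambda\partial_3U^0\cdot\partial_3Z .
\end{equation}
Here we integrated $\la\psi,v\cdot\nabla\hat Z\ra$ by parts. The boundary term vanishes by \eqref{JJ}, since $\psi=-\hat J_{\partial_3U^0}$ on the plane.

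Identity \eqref{vw} is the very weak formulation of \eqref{first}. By \eqref{ZL2} and the smallness of $\delta_0$, it has at most one solution in $L^2$. Hence the whole family converges. \qed

\subsection{Existence: proof of Theorem \ref{T4}(ii)}
Let $\varpi(x)=\la\eps x\ra^{-2}$ and $w(v)=\la v\ra^3\sqrt m$. Let $\mathcal X$ be the space with norm $\operatorname{ess\,sup}w|f|/\varpi$. Note that $\|f(x)\|_\nu\le C\varpi(x)\|f\|_{\mathcal X}$.

\begin{lemma}\label{infty}
Assume \eqref{facet}. Let $f$ solve \eqref{lin} with $r=0$, $\|\nu^{-1}g\|_{\mathcal X}\le1$ and $[f]\le\varpi$. Then $\|f\|_{\mathcal X}\le C$, uniformly in $0<\eps\le1$.
\end{lemma}

\begin{proof}
Let $\mathcal R\phi$ be the solution $k$ of $v\cdot\nabla k+\nu k=\nu\phi$ with Maxwell reflection. Then $\mathcal R\phi(x,v)$ is the mean value of $\phi$ at the end of a random path. The path runs backward from $(x,v)$, is reflected according to $\mathcal B$, and is stopped at rate $\nu$.

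The length of the path has an exponential tail, because $\nu\ge c|v|$. The number of wall hits has a geometric tail. Indeed, at each hit, with probability at least $c$, the path leaves in the cone $\mathcal C$ and never returns. Specular hits preserve $w$, and $w^{-3/2}$ is integrable for the diffuse law. Hence $\mathcal R$ is bounded on $\mathcal X$.

For small $c$, Green's formula shows that $\mathcal R$ is also bounded on $L^1(e^{-c|x|}\nu m)$ and on $\mathcal Y=L^2(e^{-c|x|}\nu m)$. It gives uniqueness in $\mathcal Y$ as well. Since $f\in\mathcal Y$,
\begin{equation}\label{duh}
f=\mathcal R\nu^{-1}Kf+\mathcal R\nu^{-1}g .
\end{equation}
By Grad's estimate \cite{CIP}, the kernel of $m^{1/2}Km^{-1/2}$ is at most $C|v-v_*|^{-1}e^{-c|v-v_*|^2}$. So, up to an arbitrarily small operator on $\mathcal X$ and $\mathcal Y$, we may replace $\nu^{-1}K$ by an operator $K_1$ whose kernel is bounded and compactly supported.

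Consider $K_1\mathcal RK_1\phi$. It has compact support in $v$. It is bounded by a constant times the mean of $\|\phi(Y)\|_\nu$, where $Y$ is the end point of a path from $x$ whose initial velocity has law $m$. Call a \emph{leg} a maximal part of the path without diffuse reflection. Call the path \emph{good} if its length and its number of hits are at most $N_0$, and its last leg has length at least $1/N_0$.

The probability of a bad path tends to zero as $N_0\to\infty$, uniformly in $x$. By Cauchy--Schwarz and the bounds above, the bad paths contribute a small operator on both $\mathcal X$ and $\mathcal Y$.

Now take a good path whose last leg starts at $z$ in direction $\omega$ and has length $t$. By \eqref{facet}, $Y=\iota(z+t\omega)$, where $\iota$ is one of boundedly many products of plane reflections. Given the past, $(t,\omega)$ has bounded density. As $t\ge1/N_0$, the good paths give $Y$ a bounded density supported in $B_{N_0}(x)$. Their contribution to $K_1\mathcal RK_1f$ is thus at most $C\|f\|_{B_{N_0}(x)}\le C\varpi(x)$.

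Iterating \eqref{duh} once, we obtain $f=\mathcal Tf+f_1$. Here $\|f_1\|_{\mathcal X}\le C$, and $\mathcal T$ has norm at most $\frac12$ on $\mathcal X$ and on $\mathcal Y$. Hence $f=\sum_k\mathcal T^kf_1$, and $\|f\|_{\mathcal X}\le C$.
\end{proof}

Let $g\in\N^\perp$ satisfy $w|g|\le\eps^2\nu\varpi^2$. Adding the solutions of Proposition \ref{green} gives a solution of \eqref{lin} with $r=0$. It depends linearly on $g$, and
\[
[f](x)\le C\eps^2\sum_{y\in\Z^3}\la x-y\ra^{-2}\varpi(y)^2\le C\eps\,\varpi(x).
\]
By Lemma \ref{infty}, $\|f\|_{\mathcal X}\le C\eps$. We also have $w|\Gamma(f_1,f_2)|\le C\nu\varpi^2\|f_1\|_{\mathcal X}\|f_2\|_{\mathcal X}$, by \cite[Lemma 5]{Guo}. Replace $S$ by $\delta S$ with $\delta$ small. The contraction principle then solves \eqref{lin}, \eqref{forced} in the ball $\|f\|_{\mathcal X}\le C\delta\eps$. This gives the required bound on $f^\eps$.

It remains to prove positivity. Let $k$ be the negative part of $1+f$. It is supported in $|v|\ge V_\eps$, where $V_\eps\to\infty$ as $\eps\to0$. For small $\eps$, this support avoids that of $S$, the collision frequency of $F$ is at least $\nu/2$, and $P_\gamma(1+f)>0$. With $\Gamma^+$ the gain part of $\Gamma$, we therefore have
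\[
v\cdot\nabla k+\tfrac12\nu k\le2\,\mathbf 1_{|v|\ge V_\eps}\Gamma^+(1+|f|,k),\qquad k\le\mathcal Bk\quad\text{for }v\cdot n<0 .
\]
Grad's estimate and the bilinear bound hold for the gain terms separately. The bound for $\mathcal R$ on $\mathcal X$ also holds with $\nu/2$ in place of $\nu$. Thus $\|k\|_{\mathcal X}\le C(V_\eps^{-1}+\eps)\|k\|_{\mathcal X}$, and $k=0$. \qed

\end{document}
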